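# The least-expanding small sets of the noisy hypercube

Claude

*Autonomous unpublished manuscript*

**Abstract.** The small-set expansion theorem bounds the noise stability of a set $A\subseteq\{-1,1\}^n$ in terms of its density, and Hamming balls nearly attain the bound. We solve the corresponding inverse problem. If the noise stability of $A$ is at least $\delta\le 1/e$ times that of a Gaussian halfspace of the same measure, then some halfspace $H$ satisfies $|A\cap H|\ge\delta^{C}|A\cup H|$. The exponent $C$ depends only on the noise rate, and not on the dimension or the density.

This follows from a two-sided characterization of the near-extremal sets, tight up to polynomial factors. We also prove a Gaussian version, and a version in which $A$ is compared with the best set of its own size and dimension. The proofs combine an entropy decomposition into product measures with a shifting argument that removes all logarithmic losses.

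## 1 Introduction

Hypercontractivity has been a basic tool in the analysis of Boolean functions since the work of Kahn, Kalai and Linial [KKL88]; see the book [O'D14]. This paper is about the sets on which it is nearly tight.

Let $\mu$ be the uniform measure on $\{-1,1\}^n$ and fix $\rho\in(0,1)$. Draw $\mathbf x\sim\mu$, and obtain $\mathbf y$ by flipping each bit independently with probability $(1-\rho)/2$. The *noise stability* of a set $A$ is
$$\mathrm{Stab}_\rho(A):=\Pr[\mathbf x\in A\text{ and }\mathbf y\in A].$$
The small-set expansion theorem says that $\mathrm{Stab}_\rho(A)\le\alpha^{2/(1+\rho)}$, where $\alpha=\mu(A)$.

Hamming balls come close to this bound. As $n\to\infty$, their stability tends to $\Lambda_\rho(\alpha)$, the probability that two $\rho$-correlated standard Gaussian vectors both land in a fixed halfspace of measure $\alpha$. By Borell's theorem [Bor85], no set of that Gaussian measure does better. For $\alpha\le1/2$ one has (see [KKMO07])
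$$\Lambda_\rho(\alpha)=\Theta_\rho\Big(\alpha^{2/(1+\rho)}\,(\log(1/\alpha))^{-\rho/(1+\rho)}\Big).\tag{1}$$

**Near-extremal sets for edge isoperimetry.** For the ordinary hypercube graph, the structure of near-extremal sets is known at every density. Ellis [Ell11] showed that a set with very small isoperimetric excess is close to a subcube. Keevash and Long [KL18] and Keller and Lifshitz [KeLi18] treated any bounded excess, where the set is close to a union of boundedly many subcubes. In these results the error is measured relative to the size of the set.

**Near-extremal sets for noise stability.** Less is known for the noisy hypercube. Benjamini, Kalai and Schramm [BKS99] related the noise stability of monotone sets of constant density to correlation with halfspaces. Mossel and Neeman [MN18] showed that this relation fails without monotonicity.

For small sets, Kalai, Keller and Mossel [KKM16, Open Problem 6.2] asked which functions make the level-1 inequality tight up to a constant; this inequality is the $\rho\to0$ form of small-set expansion. Keller and Klein [KK19] proved that halfspaces do. They also proved that every such function has covariance $\Omega(\alpha)$ with some halfspace, whose measure need not be comparable to $\alpha$. For fixed $\rho$, Kirshner and Samorodnitsky [KS21] showed that Hamming balls are optimal up to a factor $\mathrm{poly}(n)$.

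In Gaussian space, robust versions of Borell's theorem were proved by Mossel and Neeman [MN15] and by Eldan [Eld15]. The recent preprint [Sym26, Theorem 15.1] uses stability of hypercontractivity to obtain one for small sets, with error relative to the mass. These results bound the distance to a single halfspace, so they concern sets that are very close to optimal. A union of two distant halfspaces of equal measure is already far from every halfspace, although it is optimal up to a constant factor.

To our knowledge, the following question has remained open both on the cube and in Gaussian space.

> Suppose a small set has noise stability within a constant factor of $\Lambda_\rho(\alpha)$. Must it share a constant fraction of its points with a halfspace of comparable size, with constants independent of both $n$ and $\alpha$?

### 1.1 Our contributions: Inverse theorems for small-set expansion

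We answer the question affirmatively, with polynomial bounds. We compare sets at their own scale, using
$$J(A,H):=\frac{\mu(A\cap H)}{\mu(A\cup H)}.$$
For $0<\alpha\le1/2$, let $t=t(\alpha)>1$ solve $e^{-t^2/2}/t=\alpha$. Up to $O(1/t)$, this is the distance from the origin to a Gaussian halfspace of measure $\alpha$.

**Definition.** Let $K\ge1$. A set $A$ of density $\alpha\in(0,1/2]$ is *$K$-aligned* if there is a unit vector $u\in\mathbb R^n$ with
$$\sum_i u_i^4\le\frac K{t^4}\qquad\text{and}\qquad\mu\Big(A\cap\Big\{x:u\cdot x\ge t-\frac Kt\Big\}\Big)\ge e^{-K}\alpha .$$

**Our results.** We prove three theorems.

1. The main one says that the least $K$ for which $A$ is aligned determines $\mathrm{Stab}_\rho(A)/\Lambda_\rho(\alpha)$ up to polynomial factors.
2. Every unit vector has $\sum u_i^4\ge1/n$, so no set comes near $\Lambda_\rho(\alpha)$ when $n\ll\log^2(1/\alpha)$. The second theorem covers this range by comparing $A$ with the best set in the same dimension.
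3. The third answers the question in Gaussian space.

**Theorem 1** (Characterization of the near-extremal sets). *For every $\rho\in(0,1)$ there is $C$ such that the following hold for all $n$, all $A\subseteq\{-1,1\}^n$ of density $\alpha\in(0,1/2]$, and all $K\ge1$.*

*(a) If $\mathrm{Stab}_\rho(A)\ge e^{-K}\Lambda_\rho(\alpha)$, then $A$ is $CK$-aligned.*

*(b) If $A$ is $K$-aligned, then $\mathrm{Stab}_\rho(A)\ge e^{-CK}\Lambda_\rho(\alpha)$.*

**Theorem 2** (Comparison with the optimum in fixed dimension). *For all $\rho,\varepsilon\in(0,1)$ there is $C$ with the following property. Let $2^{\varepsilon n}\le|A|\le2^{n-1}$ and $\alpha=\mu(A)$, and suppose $\mathrm{Stab}_\rho(A)\ge\delta\max_{|B|=|A|}\mathrm{Stab}_\rho(B)$ with $\delta\in(0,1]$. Then some halfspace $H$ has*
$$J(A,H)\ge\Big(\frac{\delta}{2\log(1/\alpha)}\Big)^{C}.$$
*If also $|A|\le2^{(1-\varepsilon)n}$, then $H$ can be taken to be a Hamming ball.*

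**Theorem 3** (Borell's theorem far from equality). *For every $\rho\in(0,1)$ there is $C$ with the following property. If $A\subseteq\mathbb R^n$ has Gaussian measure $\alpha\in(0,1/2]$ and Gaussian noise stability at least $\delta\Lambda_\rho(\alpha)$, where $0<\delta\le1/e$, then some halfspace $H$ has $J(A,H)\ge\delta^C$ with respect to Gaussian measure.*

Theorems 1 and 3 lose nothing as $\alpha\to0$. We do not know whether the logarithm in Theorem 2 can be removed. Theorem 1 has the following consequences.

**Corollary 4.** *Let $A\subseteq\{-1,1\}^n$ have density $\alpha\in(0,1/2]$, and let $0<\delta\le1/e$. Below, $C$ depends only on the correlations involved.*

1. *If $\mathrm{Stab}_\rho(A)\ge\delta\Lambda_\rho(\alpha)$, then $J(A,H)\ge\delta^C$ for some halfspace $H$.*
2. *Under the same hypothesis, $\mathrm{Stab}_{\tilde\rho}(A)\ge\delta^C\Lambda_{\tilde\rho}(\alpha)$ for every $\tilde\rho\in(0,1)$.*
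3. *For every $A$, there are at most $\delta^{-C}$ halfspaces, each of density at most $\delta^{-C}\alpha$, such that the part $R$ of $A$ outside all of them has $\mathrm{Stab}_\rho(R)\le\delta\Lambda_\rho(\alpha)$.*

## 2 Technical overview

### 2.1 The characterization: Overview of Theorem 1

We first show that a nonnegative function which nearly saturates hypercontractivity correlates with an exponential $e^{b\cdot x}$. We follow the semigroup proof of Gross [Gro75] and record what it loses at each time. The loss controls the dual total correlation of an associated measure, and conditioning on a random half of the coordinates then produces a product measure.

This step builds on several earlier ideas. Austin [Aus20] used conditioning to turn small dual total correlation into a mixture of near-product measures, in transportation distance. Eldan, Lehec and Shenfeld [ELS20] studied mixtures as the near-extremizers of the Gaussian log-Sobolev inequality. Keevash and Long [KL18] controlled the mutual information across a partition by the isoperimetric excess.

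Applying this directly to $1_A$ is not enough. By (1), even a Hamming ball misses the hypercontractive bound by a power of $t$, so we would only get an overlap of $t^{-O(1)}$. Instead we split the noise into two equal steps and apply the result to the function $g$ obtained from $1_A$ after the first step. The hypothesis bounds the norm after the second step from below. If we can bound the norm of $g$ from above, up to a constant, then $g$ is nearly extremal with no loss in $t$.

The required upper bound is Proposition 12. The weak overlap bound lets us cover the relevant part of $A$ by $t^{O(1)}$ halfspaces at distance $\Omega(t)$ from the origin. Inside one such halfspace, we add up about $t$ shifted and reweighted copies of the set. Their correlations with a smooth function add linearly, while their $L^p$ norms add only in $p$-th powers. This gains exactly the missing power of $t$. Related perturbation arguments appear in work on Talagrand's convolution conjecture [EL18, Leh16, Che25, LGF26], although we do not use those results.

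### 2.2 Fixed dimension: Overview of Theorem 2

For very small sets, ordinary hypercontractivity is far from tight. We change the exponents along the semigroup so that a prescribed product function is an exact extremizer. The convexity that makes this possible is the one behind the nonlinear log-Sobolev inequalities of Polyanskiy and Samorodnitsky [PS19]. The loss along the flow has the same form as before, so one argument handles both settings.

### 2.3 Gaussian space: Overview of Theorem 3

We simulate each Gaussian coordinate by a block of bits and apply Theorem 1. We then show that averaging the normal vector within each block moves the threshold by only $O(K/t)$.

## 3 Preliminaries

Logarithms are natural. Norms and inner products of functions are taken with respect to $\mu$, the Euclidean norm is $|\cdot|$, and $p'=p/(p-1)$. Positive constants $c,C$ may change from line to line. They depend only on the parameters declared fixed, and never on $n$, $\alpha$ or $K$.

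**Hypercontractivity.** The noise operator is $T_\sigma f(x)=\mathbb E_{z\sim\mu}\big[f(z)\prod_i(1+\sigma x_iz_i)\big]$. It is self-adjoint, and $\mathrm{Stab}_\rho(A)=\|T_{\sqrt\rho}1_A\|_2^2$.

Call $(\sigma,p,q)$ *critical* if $1<p<q$ and $\sigma=\sqrt{(p-1)/(q-1)}$. In that case $(\sigma,q',p')$ is also critical, and $\|T_\sigma f\|_q\le\|f\|_p$ [Bon70, Bec75, Gro75]. We also use the standard consequence of Minkowski's inequality that, for $p\le q$, the $L^p\to L^q$ norm of a tensor product is at most the product of the norms.

**Exponentials.** The function $T_\sigma e^{c\cdot x}$ is a positive multiple of $e^{b\cdot x}$, where $\tanh b_i=\sigma\tanh c_i$. Given $p$, we write $\varphi_b:=e^{b\cdot x}/\|e^{b\cdot x}\|_{p'}$. With $\beta=p'b$,
$$\varphi_b=e^{Z/p'},\qquad Z(x)=\beta\cdot x-\sum_i\log\cosh\beta_i,\tag{2}$$
and $e^Z$ is the density of the product measure with means $\tanh\beta_i$.

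**Fact 5.** *Suppose $\mu(B)\le\alpha$ and $\langle1_B,\varphi_b\rangle\ge\eta\alpha^{1/p}$. Then the halfspace $H=\{\varphi_b\ge(\eta/2)\alpha^{-1/p'}\}$ satisfies $\mu(H)\le(2/\eta)^{p'}\alpha$ and $\mu(B\cap H)\ge(\eta/2)^p\alpha$.*

*Proof.* The first bound is Markov's inequality. The set $B\setminus H$ contributes at most $(\eta/2)\alpha^{1/p}$ to the inner product. By Hölder's inequality, $B\cap H$ contributes at most $\mu(B\cap H)^{1/p}$. ∎

**Sums of independent variables.** For a unit vector $u$ and $\theta>0$, Hoeffding's inequality gives $\mu(u\cdot x\ge\theta)\le e^{-\theta^2/2}$. By [BD15], this probability is also at most $3.2\Pr[N(0,1)\ge\theta]$.

**Fact 6** (Berry–Esseen). *Suppose a sum of independent variables has variance $V>0$, and each summand is within $L_0$ of its mean. Then its distribution function is within $L_0/\sqrt V$ of that of the Gaussian with the same mean and variance.*

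**Entropy.** We write $\mathsf H$, $I$ and $\mathrm{KL}$ for entropy, mutual information and relative entropy. For $X\sim m$ on the cube, put $m_i:=\mathbb E[X_i\mid X_{-i}]$. The *dual total correlation* of $m$ is
$$\mathrm{DTC}(m):=\mathsf H(X)-\sum_i\mathsf H(X_i\mid X_{-i})\ge0.$$

## 4 Near-extremal functions correlate with exponentials

### 4.1 Structural ingredient: finding a product measure

**Lemma 7.** *Let $m$ be a probability measure of full support on $\{-1,1\}^n$, and let $\omega\in[0,1]$. There are a probability measure $\nu$ and a product measure $\pi$, with means $v_i\in(-1,1)$, such that*
$$\mathrm{KL}(\nu\|m)+\mathrm{KL}(\nu\|\pi)+\sum_i(v_i^2-\omega)^2\le37\Big(\mathrm{DTC}(m)+\sum_i\mathbb E_m(m_i^2-\omega)^2\Big).$$

*Proof.* Let $X\sim m$ and $\Delta=\mathrm{DTC}(m)$. Let $S_\lambda$ contain each coordinate independently with probability $\lambda$, and put
$$h(\lambda)=\sum_i\mathbb E\,\mathsf H(X_i\mid X_{S_\lambda\setminus\{i\}}).$$
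This function is nonincreasing, and it is the derivative of $\mathbb E\,\mathsf H(X_{S_\lambda})$. Hence $\Delta=\int_0^1(h(\lambda)-h(1))\,d\lambda$, and so
$$h(1/2)-h(1)\le2\Delta.\tag{3}$$
Also, for every set $S$,
$$I(X_S;X_{S^c})=\mathsf H(X)-\mathsf H(X_S\mid X_{S^c})-\mathsf H(X_{S^c}\mid X_S)\le\Delta.\tag{4}$$

Take $S=S_{1/2}$, independent of $X$. Given $S$ and $X$, draw $W_S$ from $m(\cdot\mid X_{S^c})$ and, independently, $W_{S^c}$ from $m(\cdot\mid X_S)$. For each fixed $S$, both $(X_S,W_{S^c})$ and $(W_S,X_{S^c})$ have law $m$.

Let $\nu$ be the law of $X$ given $(S,W)$. Let $\pi$ be the product measure with means
$$v_i=\mathbb E_m[x_i\mid x_{S^c}=W_{S^c}]\quad(i\in S),\qquad v_i=\mathbb E_m[x_i\mid x_S=W_S]\quad(i\notin S).$$
We bound the expectation of each of the three terms.

The two halves of $W$ are independent given $(S,X)$. By (4),
$$\mathbb E\,\mathrm{KL}(\nu\|m)=I(X;W\mid S)\le I(X;W_S\mid S)+I(X;W_{S^c}\mid S)\le2\Delta.$$

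Next, $\mathbb E[-\log\pi(X)]=h(1/2)$ and $\mathsf H(X)=h(1)+\Delta$. By (3),
$$\mathbb E\,\mathrm{KL}(\nu\|\pi)=\mathbb E\,\mathrm{KL}(\nu\|m)+h(1/2)-\mathsf H(X)\le3\Delta.$$

Finally, $v_i$ has the same law as $\bar v_i$, the conditional mean of $X_i$ given the half of $X$ that does not contain $i$. Pinsker's inequality and (3) give
$$\sum_i\mathbb E(\bar v_i-m_i)^2\le2(h(1/2)-h(1))\le4\Delta.$$
Since $(\bar v_i^2-\omega)^2\le2(m_i^2-\omega)^2+8(\bar v_i-m_i)^2$, the third term has expectation at most $32\Delta+2\sum_i\mathbb E(m_i^2-\omega)^2$. Some outcome of $(S,W)$ does at least as well as the average. ∎

### 4.2 The loss along the semigroup

**Proposition 8.** *Fix $\sigma\in(0,1)$, $q>1$ and $a_0\in[0,1)$. There is a continuous function $p:[0,a_0]\to(1,q)$, with $p(0)=1+\sigma^2(q-1)$, for which the following hold. Let $a\in[0,a_0]$, $p=p(a)$ and $M=\|1+\sigma ax_1\|_q/\|1+ax_1\|_p$. Let $f\ge0$ be a nonzero function on $\{-1,1\}^n$.*

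1. *$\|T_\sigma f\|_q\le M^n\|f\|_p$.*
2. *If $\|T_\sigma f\|_q\ge e^{-D}M^n\|f\|_p$, then there are $b\in[-C,C]^n$ and $b_*\in[ca,Ca]$ with*
$$\langle f,\varphi_b\rangle\ge e^{-CD}\|f\|_p\qquad\text{and}\qquad\sum_i(b_i^2-b_*^2)^2\le CD.$$

The case $a=0$ is ordinary hypercontractivity: the triple is critical, $M=1$ and $b_*=0$.

*Proof.* **A one-variable inequality.** For $r>1$, define the even functions
$$d(z)=z\tanh z-\log\cosh z,\qquad e_r(z)=\frac{\sinh(z/r)\sinh(z/r')}{\cosh z}.$$
Write $\operatorname{shc}z=(\sinh z)/z$. Differentiation gives $d'(z)=z/\cosh^2z$ and $e_r'=s_r\,d'$, where
$$s_r(z)=\frac{\operatorname{shc}(2z/r)+\operatorname{shc}(2z/r')}{rr'}.$$

Let $r$ range over a compact subset of $(1,\infty)$. The function $s_r$ is a power series in $z^2$ with positive coefficients. So $s_r\ge c$, it increases on $[0,\infty)$, and for $w,z_*\ge0$,
$$|s_r(w)-s_r(z_*)|\ge c|w^2-z_*^2|\ge c|\tanh^2w-\tanh^2z_*|.$$
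Moreover $d'(w)\ge\frac12(\tanh^2w)'$. With $s=s_r(z_*)$, it follows that
$$(e_r-sd)(z)-(e_r-sd)(z_*)=\int_{z_*}^{|z|}(s_r(w)-s)\,d'(w)\,dw\ge c(\tanh^2z-\tanh^2z_*)^2.\tag{5}$$

**The exponents.** Put $\tau_0=\log(1/\sigma)$ and $y(\tau)=\operatorname{artanh}(ae^{-\tau})$. Solve backwards on $[0,\tau_0]$ the equation
$$\dot r=r^2s_r(ry)=(r-1)\big[\operatorname{shc}(2y)+\operatorname{shc}(2(r-1)y)\big],\qquad r(\tau_0)=q.$$
The bracket lies in $[2,C]$ while $1<r\le q$, so $r$ stays in $[1+c,q]$. Define $p(a)=r(0)$. This is continuous in $a$, and it has the stated value at $a=0$. Put $z_*=ry$ and $s=s_r(z_*)$.

**The flow.** For $\tau>0$, let $g=T_{e^{-\tau}}f>0$, and let $m$ be the probability measure proportional to $g^r\mu$. Write $m_i=\tanh z_i$. With $\partial_ig=\frac12(g|_{x_i=1}-g|_{x_i=-1})$, differentiation gives
$$\frac d{d\tau}\log\|g\|_r=\frac{\dot r}{r^2}\,\mathrm{KL}(m\|\mu)-\frac{\sum_i\mathbb E[\partial_i(g^{r-1})\,\partial_ig]}{\mathbb E\,g^r}.$$
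On an edge in direction $i$, the two values of $g$ are proportional to $e^{\pm z_i/r}$. The last fraction therefore equals $\sum_i\mathbb E_me_r(z_i)$. Also $\mathrm{KL}(m\|\mu)=\sum_i\mathbb E_md(z_i)-\mathrm{DTC}(m)$. Hence
$$\frac d{d\tau}\log\|g\|_r=-s\,\mathrm{DTC}(m)-\sum_i\mathbb E_m(e_r-sd)(z_i).$$

Let $M_\tau=\|1+ae^{-\tau}x_1\|_r/\|1+ax_1\|_p$. The same formula in one dimension gives $\frac d{d\tau}\log M_\tau=-(e_r-sd)(z_*)$. By (5),
$$-\frac d{d\tau}\log\frac{\|g\|_r}{M_\tau^n}\ge c\Big(\mathrm{DTC}(m)+\sum_i\mathbb E_m(m_i^2-\tanh^2z_*)^2\Big)\ge0.\tag{6}$$
Thus $T_{e^{-\tau}}$ has norm at most $M_\tau^n$ from $L^p$ to $L^r$. Taking $\tau=\tau_0$ proves item 1.

**The exponential.** Assume the hypothesis of item 2. Then $\|g\|_r\ge e^{-D}M_\tau^n\|f\|_p$ at all times. At some $\tau\in[\tau_0/2,\tau_0]$, the left side of (6) is at most $2D/\tau_0$.

Apply Lemma 7 at this time, with $\omega=\tanh^2z_*$, and put $\psi=(d\pi/d\mu)^{1/r'}$. Then $\|\psi\|_{r'}=1$. By Jensen's inequality under $\nu$,
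$$\frac{\langle g,\psi\rangle}{\|g\|_r}=\sum_xm(x)^{1/r}\pi(x)^{1/r'}\ge\exp\Big(-\frac{\mathrm{KL}(\nu\|m)}r-\frac{\mathrm{KL}(\nu\|\pi)}{r'}\Big)\ge e^{-CD}.$$
So $\langle f,T_{e^{-\tau}}\psi\rangle\ge e^{-CD}M_\tau^n\|f\|_p$. By duality, $\|T_{e^{-\tau}}\psi\|_{p'}\le M_\tau^n$.

The function $T_{e^{-\tau}}\psi$ is a positive multiple of $e^{b\cdot x}$, where
$$b_i=F(v_i),\qquad F(v)=\operatorname{artanh}\Big(e^{-\tau}\tanh\frac{\operatorname{artanh}v}{r'}\Big).$$
This proves $\langle f,\varphi_b\rangle\ge e^{-CD}\|f\|_p$.

Put $v_*=\tanh z_*\le1-c$ and $b_*=F(v_*)$, so that $ca\le b_*\le Ca$. The function $F$ is odd and bounded by $\operatorname{artanh}\sqrt\sigma$. It is Lipschitz on compact subsets of $(-1,1)$, uniformly in $\tau$ and $r$. Hence $|F(v)|\le C|v|$ and $\big||F(v)|-b_*\big|\le C\big||v|-v_*\big|$. Together these give $|b_i^2-b_*^2|\le C|v_i^2-v_*^2|$, and Lemma 7 bounds the sum of the squares by $CD$. ∎

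## 5 The characterization: Proof of Theorem 1

Fix a critical triple $(\sigma,p,q)$ and put
$$\Gamma(\alpha):=\alpha^{1/p}\,t^{-1/p'}=\alpha\,e^{t^2/(2p')}=e^{-t^2/(2p)}/t.$$
This quantity depends on $p$, but not on $\sigma$ or $q$. We prove Theorem 1 with $\|T_\sigma1_A\|_q$ in place of $\mathrm{Stab}_\rho(A)$ and $\Gamma(\alpha)$ in place of $\Lambda_\rho(\alpha)$. The stated theorem is the case $(\sqrt\rho,1+\rho,2)$, where $\Lambda_\rho=\Theta(\Gamma^2)$ by (1).

### 5.1 The main technical lemma

We first show that hypercontractivity survives a square-summable increase in the correlations.

**Lemma 9.** *If $\sigma_1,\dots,\sigma_n\in[\sigma,(1+\sigma)/2]$, then $T_{\sigma_1}\otimes\dots\otimes T_{\sigma_n}$ has norm at most $\exp\big(C\sum_i(\sigma_i-\sigma)^2\big)$ from $L^p$ to $L^q$.*

*Proof.* By tensorization and positivity, it suffices to treat $f=1+vx_1$ with $|v|\le1$. Apply (6) with $n=1$ and $a=0$. There $|m_1|\ge\sigma|v|$, so
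$$\|1+\sigma vx_1\|_q\le e^{-cv^4}\|f\|_p.$$
The function $z\mapsto\log\|1+zx_1\|_q$ is smooth and even on $|z|\le(1+\sigma)/2$, so its derivative is $O(|z|)$. Therefore
$$\log\frac{\|1+\sigma_ivx_1\|_q}{\|f\|_p}\le C(\sigma_i-\sigma)v^2-cv^4\le C'(\sigma_i-\sigma)^2.\qquad∎$$

The next lemma improves hypercontractivity for sets that lie far from the origin.

**Lemma 10.** *If $B\subseteq\{x:u\cdot x\ge\theta\}$ with $|u|=1$ and $\theta\ge1$, then $\|T_\sigma1_B\|_q\le C\theta^{-1/p'}\mu(B)^{1/p}$.*

*Proof.* Let $h\ge0$ with $\|h\|_{q'}=1$, and put $G=T_\sigma h$. By duality it suffices to bound $\langle1_B,G\rangle$.

Take a sufficiently small constant $\kappa>0$ and set
$$\epsilon_i=\kappa|u_i|,\qquad\sigma_i=\frac{\sigma}{1-\epsilon_i},\qquad\widetilde G=(T_{\sigma_1}\otimes\dots\otimes T_{\sigma_n})h.$$
Lemma 9, for the critical triple $(\sigma,q',p')$, gives $\|\widetilde G\|_{p'}\le C$.

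**The shifts.** For $|s|\le\kappa$, couple $\mathbf x\sim\mu$ with $\mathbf y$ independently in each coordinate. With probability $1-\epsilon_i$, let $\mathbf y_i=\mathbf x_i$. Otherwise, let $\mathbf y_i$ be a fresh sign with mean $su_i/\epsilon_i$. Then
$$\mathbb E[\mathbf y_i\mid\mathbf x]=(1-\epsilon_i)\mathbf x_i+su_i.$$
The density of $\mathbf y$ is $\ell_s(y)=\prod_i(1+su_iy_i)$, and $\ell_s\le e^{su\cdot y}\le2\ell_s$. Put $\chi_s(y)=\Pr[\mathbf x\in B\mid\mathbf y=y]$, so that $\mathbb E_\mu[\ell_s\chi_s]=\mu(B)$.

Let $\mathcal S$ be the set of integer multiples of $1/\theta$ in $[-\kappa,\kappa]$. Then $\kappa\theta\le|\mathcal S|\le2\theta$. Define
$$\Psi=\sum_{s\in\mathcal S}w_s\chi_s,\qquad w_s(y)=e^{su\cdot y/p}.$$
We claim that
$$\langle\Psi,\widetilde G\rangle\ge c|\mathcal S|\,\langle1_B,G\rangle\qquad\text{and}\qquad\|\Psi\|_p^p\le C|\mathcal S|\,\mu(B).\tag{7}$$
Given (7), Hölder's inequality yields $\langle1_B,G\rangle\le C|\mathcal S|^{-1/p'}\mu(B)^{1/p}$, which proves the lemma.

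**The first bound in (7).** Since $e^{su\cdot y}\ge\ell_s$,
$$\langle w_s\chi_s,\widetilde G\rangle\ge\mathbb E\big[1_B(\mathbf x)\,e^{-su\cdot\mathbf y/p'}\,\widetilde G(\mathbf y)\big].$$
Expand $\widetilde G(y)=\mathbb E_z\big[h(z)\prod_i(1+\sigma_iy_iz_i)\big]$. Fix $x$ and $z$, and put $\omega_i=1+\sigma x_iz_i\ge1-\sigma$.

The factor $e^{-su_i(\mathbf y_i-x_i)/p'}$ equals $1$ except with probability at most $\kappa|u_i|$, and it is always $1+O(\kappa|u_i|)$. Since $\sigma_i(1-\epsilon_i)=\sigma$,
$$\mathbb E\Big[(1+\sigma_i\mathbf y_iz_i)\,e^{-su_i(\mathbf y_i-x_i)/p'}\,\Big|\,\mathbf x=x\Big]=\omega_i+s\sigma_iu_iz_i+O(\kappa^2u_i^2)\ge\omega_i\exp\Big(\frac{s\sigma_iu_iz_i}{\omega_i}-Cu_i^2\Big).$$
Multiplying over $i$ gives
$$\langle w_s\chi_s,\widetilde G\rangle\ge c\,\mathbb E_{x,z}\Big[1_B(x)h(z)\,e^{sY(x,z)}\prod_i\omega_i\Big],\qquad Y=\sum_i\frac{\sigma_iu_iz_i}{\omega_i}-\frac{u\cdot x}{p'}.$$
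The function $Y$ does not depend on $s$, and $\mathcal S$ is symmetric, so $\sum_se^{sY}\ge|\mathcal S|$. Since $\mathbb E_z[h(z)\prod_i\omega_i]=G(x)$, the first bound follows.

**The second bound in (7).** We show that for every $y$,
$$\Psi(y)^p\le CQ,\qquad Q:=\sum_sw_s(y)^p\chi_s(y).$$
This suffices, because $\mathbb E_\mu Q\le2|\mathcal S|\mu(B)$. We may assume $Q>0$.

Suppose first that $u\cdot y\ge\theta/2$. Consecutive weights $w_s$ then have ratio at least $e^{1/(2p)}$. As $\chi_s\le1$, the terms of $\Psi$ with $w_s\le Q^{1/p}$ sum to at most $CQ^{1/p}$. The remaining terms sum to at most $Q^{(1-p)/p}Q=Q^{1/p}$.

Now suppose that $u\cdot y<\theta/2$. Given $\mathbf y=y$, the coordinates of $\mathbf x$ are independent, and $\Pr[\mathbf x_i\ne y_i\mid\mathbf y=y]\le\epsilon_i/(1-\kappa)\le2\epsilon_i$. Hence
$$\chi_s(y)\le e^{-\theta/2}\,\mathbb E\big[e^{u\cdot(\mathbf x-y)}\mid\mathbf y=y\big]\le e^{-\theta/2}\prod_i(1+Cu_i^2)\le Ce^{-\theta/2}.$$
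So $\sum_s\chi_s\le C$, and Hölder's inequality gives $\Psi^p\le(\sum_s\chi_s)^{p-1}Q\le CQ$. ∎

### 5.2 An upper bound for all sets

Lemma 10 extends to unions of many halfspaces. We use half of the coordinates to select a direction, and shift in the other half.

**Lemma 11.** *Let $u^1,\dots,u^k$ be unit vectors, with $1\le k\le\frac14e^{\theta^2/128}$ and $\theta>0$. If $B\subseteq\bigcup_j\{u^j\cdot x\ge\theta\}$, then $\|T_\sigma1_B\|_q\le C\theta^{-1/p'}\mu(B)^{1/p}$.*

*Proof.* The hypothesis forces $\theta\ge4$. For $S\subseteq[n]$, let $j(x_S)$ be the first index maximizing $u^j_S\cdot x_S$. Put
$$B_S=\big\{x\in B:\ u^{j(x_S)}_{S^c}\cdot x_{S^c}\ge\theta/4\big\}.$$

Fix $x\in B$ and choose $S$ uniformly. By Hoeffding's inequality and a union bound, with probability at least $1/2$ every $j$ satisfies
$$|u^j_S\cdot x_S-u^j_{S^c}\cdot x_{S^c}|\le\theta/8.$$
In that event, the selected index has $u^j_S\cdot x_S\ge7\theta/16$, and hence $u^j_{S^c}\cdot x_{S^c}\ge5\theta/16$. Thus $1_B\le2\,\mathbb E_S1_{B_S}$, and it suffices to treat a fixed $S$.

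For $z\in\{-1,1\}^S$, let $B_z\subseteq\{-1,1\}^{S^c}$ be the fiber of $B_S$ over $z$. It is empty or lies in a halfspace at distance at least $\theta/4$ from the origin. By Lemma 10,
$$f(z):=\|T_\sigma1_{B_z}\|_q\le C\theta^{-1/p'}\mu(B_z)^{1/p}.$$
Minkowski's inequality and hypercontractivity in the variable $z$ now give
$$\|T_\sigma1_{B_S}\|_q\le\|T_\sigma f\|_q\le\|f\|_p\le C\theta^{-1/p'}\mu(B)^{1/p}.\qquad∎$$

**Proposition 12.** *Every set $A$ of density $\alpha\in(0,1/2]$ satisfies $\|T_\sigma1_A\|_q\le C\,\Gamma(\alpha)$.*

*Proof.* For bounded $t$ this is hypercontractivity, so assume that $t$ is large.

Suppose $B\subseteq A$ has $\|T_\sigma1_B\|_q>\alpha^{1/p}/t$. Then $\mu(B)^{1/p}>\alpha^{1/p}/t$, and Proposition 8 applies to $1_B$ with $a=0$ and $D=\log t$. It gives $b\in[-C,C]^n$ with $\langle1_B,\varphi_b\rangle\ge t^{-C}\alpha^{1/p}$.

By Fact 5, some halfspace $H$ has $\mu(B\cap H)\ge t^{-C}\alpha$. In the notation of (2), the points of $H$ satisfy
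$$Z\ge\log(1/\alpha)-C\log t\ge t^2/4.$$
In particular $\beta\neq0$. The $\beta_i$ are bounded, so $\log\cosh\beta_i\ge c\beta_i^2$. On $H$ we therefore have $\beta\cdot x\ge t^2/4+c|\beta|^2\ge\sqrt c\,t|\beta|$. Thus $H$ lies at distance at least $\theta:=\sqrt c\,t$ from the origin.

Start with $B=A$ and remove such halfspaces until $\|T_\sigma1_B\|_q\le\alpha^{1/p}/t\le\Gamma(\alpha)$. This takes at most $t^C\le\frac14e^{\theta^2/128}$ steps. Apply Lemma 11 to the removed part, and add the two bounds. ∎

### 5.3 Proof of Theorem 1

**Part (a).** Assume $\|T_\sigma1_A\|_q\ge e^{-K}\Gamma$, where $\Gamma=\Gamma(\alpha)$.

Every set is $2t^2$-aligned. Indeed, $t^2\le2\log(1/\alpha)\le2n$, and for one of the vectors $u=\pm(1,\dots,1)/\sqrt n$, at least half of $A$ satisfies $u\cdot x\ge0$. Alignment is monotone in $K$, so we may assume $K\le c_0t^2$ for a small constant $c_0$. In particular, $t$ is large.

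*Step 1: finding an exponential.* Put $r=1+(p-1)/\sigma$. Both $(\sqrt\sigma,p,r)$ and $(\sqrt\sigma,r,q)$ are critical. Let $g=T_{\sqrt\sigma}1_A$. By hypercontractivity for the second triple and Proposition 12 for the first,
$$e^{-K}\Gamma\le\|T_{\sqrt\sigma}\,g\|_q\le\|g\|_r\le C\Gamma.$$
So Proposition 8 applies to $g$ and the second triple, with $a=0$ and $D=O(K)$. It gives $\tilde b\in[-C,C]^n$ with $\sum\tilde b_i^4\le CK$ and
$$\langle1_A,T_{\sqrt\sigma}\,e^{\tilde b\cdot x}\rangle=\langle g,e^{\tilde b\cdot x}\rangle\ge e^{-CK}\Gamma\,\|e^{\tilde b\cdot x}\|_{r'}\ge e^{-CK}\Gamma\,\|T_{\sqrt\sigma}\,e^{\tilde b\cdot x}\|_{p'}.$$
Define $b$ by $\tanh b_i=\sqrt\sigma\tanh\tilde b_i$, and take $\beta$ and $Z$ as in (2). For a constant $C_1$, we have
$$\mathbb E[1_Ae^{Z/p'}]\ge e^{-C_1K}\Gamma,\qquad\max_i|\beta_i|\le C,\qquad\sum_i\beta_i^4\le CK.\tag{8}$$

*Step 2: $|\beta|$ is large.* Since $\mathbb Ee^{2Z}\le e^{2|\beta|^2}$, Hölder's inequality gives
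$$\mathbb E[1_Ae^{Z/p'}]\le\alpha^{1/p+1/(2p')}e^{|\beta|^2/p'}.$$
Comparing with (8), and taking $c_0$ small, we get
$$|\beta|^2\ge\tfrac12\log(1/\alpha)-\log t-p'C_1K\ge t^2/8.$$

Under the measure $e^Z\mu$, the variable $Z$ is a sum of bounded independent terms. Its variance is $\sum\beta_i^2/\cosh^2\beta_i\ge ct^2$. By Fact 6, it lies in any unit interval with probability at most $C/t$. Hence
$$\mu(k\le Z<k+1)\le Ce^{-k}/t\qquad\text{for all real }k.\tag{9}$$

*Step 3: locating the threshold.* Let $k_0=t^2/2$, so that $\Gamma=\alpha e^{k_0/p'}=e^{-k_0/p}/t$. For $R>0$,
$$\mathbb E[1_Ae^{Z/p'};\,Z<k_0-R]\le e^{-R/p'}\Gamma,\qquad\mathbb E[e^{Z/p'};\,Z\ge k_0+R]\le Ce^{-R/p}\Gamma.$$
The second bound follows by summing (9).

Take $R=C_2K$, with $C_2$ large enough that both bounds are at most $\frac14e^{-C_1K}\Gamma$. By (8), the middle range then contributes at least $\frac12e^{-C_1K}\Gamma$. There $e^{Z/p'}\le e^{R/p'}\Gamma/\alpha$, so
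$$\mu(A\cap\{Z\ge k_0-R\})\ge\tfrac12e^{-C_1K-R/p'}\alpha\ge e^{-CK}\alpha.$$

We have $\log\cosh z\ge z^2/2-z^4/12$ for all $z$. Thus every $x$ with $Z(x)\ge k_0-R$ satisfies
$$\beta\cdot x\ge\frac{t^2}2+\frac{|\beta|^2}2-CK\ge t|\beta|-CK.$$
Put $u=\beta/|\beta|$. By Step 2, these points have $u\cdot x\ge t-CK/t$, and $\sum u_i^4\le CK/t^4$. So $A$ is $CK$-aligned.

**Part (b).** Let $u$ witness that $A$ is $K$-aligned. Put $b_i=tu_i/p'$ if this number has absolute value at most $\sigma/2$, and put $b_i=0$ otherwise.

The discarded coordinates satisfy $\sum|tu_i|\le C\sum(tu_i)^4\le CK$. Hence $b\cdot x\ge t^2/p'-CK$ on a subset of $A$ of measure at least $e^{-K}\alpha$.

Let $v_i=(\tanh b_i)/\sigma\in[-\frac12,\frac12]$ and $\psi=\prod_i(1+v_ix_i)$. Then
$$T_\sigma\psi=e^{b\cdot x}\Big/\prod_i\cosh b_i\ge e^{b\cdot x-|b|^2/2}.$$
By Taylor expansion and the identity $(q'-1)/\sigma^2=p'-1$,
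$$\log\|\psi\|_{q'}\le\frac{q'-1}2|v|^2+C\sum_iv_i^4\le\frac{p'-1}2|b|^2+CK.$$
Since $|b|\le t/p'$, we conclude that
$$\|T_\sigma1_A\|_q\ge\frac{\langle1_A,T_\sigma\psi\rangle}{\|\psi\|_{q'}}\ge\alpha\exp\Big(\frac{t^2}{p'}-\frac{p'|b|^2}2-CK\Big)\ge e^{-CK}\Gamma.\qquad∎$$

### 5.4 Proof of Corollary 4

Let $H=\{u\cdot x\ge t-K/t\}$ witness $K$-alignment. If $K\le t^2/2$, the bound of [BD15] gives $\mu(H)\le3e^K\alpha$. Otherwise $\mu(H)\le1\le e^{2K}\alpha$. In both cases $J(A,H)\ge e^{-3K}/4$, so item 1 follows from Theorem 1(a).

Item 2 follows from both parts of Theorem 1, since alignment does not refer to $\rho$.

For item 3, suppose $B\subseteq A$ has $\mathrm{Stab}_\rho(B)>\delta\Lambda_\rho(\alpha)$. Proposition 12 and the inequality $\Gamma(\mu(B))\le(\mu(B)/\alpha)^{1/p}\Gamma(\alpha)$ give $\mu(B)\ge\delta^C\alpha$. As $\Lambda_\rho$ is increasing, item 1 applies to $B$. It gives a halfspace of density at most $\delta^{-C}\alpha$ that meets $B$ in measure at least $\delta^C\alpha$. Start with $B=A$, remove this halfspace, and repeat. The process stops within $\delta^{-C}$ steps. ∎

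## 6 Comparison with the optimum in fixed dimension: Proof of Theorem 2

Let $L=\log(1/\alpha)$. If $L$ is bounded we may take $H$ to be the whole cube, so assume that $L$ is large. We use Proposition 8 with $\sigma=\sqrt\rho$ and $q=2$.

**Choosing the inequality.** The function $d$ from Section 4.2 increases from $0$ to $\log2$ on $[0,\infty)$. Fix $a_0$ with $d(\operatorname{artanh}a_0)\ge(1-\varepsilon)\log2$. Since $L\le(1-\varepsilon)n\log2$, continuity gives $a\in[0,a_0]$ such that
$$n\,d(z_0)=L,\qquad\text{where }z_0=p(a)\operatorname{artanh}a.$$

Let $f$ be the multiple of $\prod_i(1+ax_i)$ with $\|f\|_p=1$. Then $\|T_\sigma f\|_2=M^n$, so $f$ attains equality in item 1 of Proposition 8. As $f>0$, the Lagrange condition gives $T_\sigma T_\sigma f=M^{2n}f^{p-1}$. By Cauchy–Schwarz, every set $B$ satisfies
$$\|T_\sigma1_B\|_2\ge M^n\langle1_B,f^{p-1}\rangle.$$

**A competitor.** Let $Z=\log f^p$ and $\pi=f^p\mu$. Under $\pi$, the variable $Z$ is a sum of bounded independent terms. Its mean is $L$. Its variance is $nz_0^2/\cosh^2z_0=\Theta(L)$, because $z_0$ is bounded. By Fact 6, for a sufficiently large constant $C_3$,
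$$\pi(L\le Z\le L+C_3)\ge c/\sqrt L.$$
The Hamming ball $B=\{Z\ge L\}$ has $\mu(B)\le e^{-L}=\alpha$, and
$$\langle1_B,f^{p-1}\rangle=\mathbb E_\pi[e^{-Z/p};\,Z\ge L]\ge c\,\alpha^{1/p}/\sqrt L.$$
Noise stability is monotone under inclusion. The hypothesis on $A$ therefore gives
$$\|T_\sigma1_A\|_2\ge c\sqrt{\delta/L}\;M^n\alpha^{1/p}.$$

**The halfspace.** Proposition 8 now applies to $1_A$ with $D=O(\log(2L/\delta))$. It gives $\langle1_A,\varphi_b\rangle\ge e^{-CD}\alpha^{1/p}$. Fact 5 turns this into a halfspace with $J(A,H)\ge e^{-CD}$, as required.

**The Hamming ball.** Suppose also that $|A|\le2^{(1-\varepsilon)n}$. Then $d(z_0)\ge\varepsilon\log2$, so $a\ge c$ and $b_*\ge c$. Write $b=b_*w+\xi$, where $w\in\{-1,1\}^n$ records the signs of $b$. Then
$$|\xi|^2\le b_*^{-2}\sum_i(b_i^2-b_*^2)^2\le CD.$$
By Cauchy–Schwarz and Hölder,
$$\langle1_A,e^{b\cdot x}\rangle^2\le\langle1_A,e^{(b-\xi)\cdot x}\rangle\;\alpha^{1/p}\,\|e^{(b+\xi)\cdot x}\|_{p'}.$$
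Since $(\log\cosh)''\le1$,
$$\|e^{(b-\xi)\cdot x}\|_{p'}\|e^{(b+\xi)\cdot x}\|_{p'}\le e^{p'|\xi|^2}\|e^{b\cdot x}\|_{p'}^2.$$
Together these give $\langle1_A,\varphi_{b_*w}\rangle\ge e^{-CD}\alpha^{1/p}$. The superlevel sets of $\varphi_{b_*w}$ are Hamming balls centered at $w$, so Fact 5 completes the proof. ∎

## 7 Gaussian space: Proof of Theorem 3

Let $\gamma$ be the standard Gaussian measure. Put $K=C(1+\log(1/\delta))$, with $C\ge1$ from Theorem 1. If $K\ge t^2/20$, take any halfspace containing half of $A$. It has $J(A,H)\ge\alpha/2\ge e^{-20K}/2$. So assume $K<t^2/20$, which in particular gives $\alpha<1/2$.

**Discretization.** Split $x\in\{-1,1\}^{nN}$ into $n$ blocks of size $N$. Let $g(x)\in\mathbb R^n$ be the vector of block sums divided by $\sqrt N$.

Approximate $A$ in measure by finite unions of boxes $A_k$. Put $B_k=\{x:g(x)\in A_k\}$, with $N=N_k$ sufficiently large. By the central limit theorem, the density and noise stability of $B_k$ converge to those of $A$. Also, the law of $g(\mathbf x)$ for uniform $\mathbf x\in B_k$ converges weakly to $\gamma(\cdot\mid A)$.

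For large $k$, Theorem 1 gives a unit vector $u$ with
$$\Pr_{\mathbf x\in B_k}[u\cdot\mathbf x\ge t_k-K/t_k]\ge e^{-K},\qquad t_k:=t(\mu(B_k))\to t.$$

**Averaging within blocks.** Write $u\cdot x=w\cdot g(x)+\xi\cdot x$, where $\xi$ sums to zero on each block. Then $|w|^2+|\xi|^2=1$.

Given $g(\mathbf x)$, the point $\mathbf x$ is uniform on a product of Hamming slices, and $\xi\cdot\mathbf x$ has mean zero. The coordinates of $\mathbf x$ are then negatively associated [JP83]. So a linear form whose coefficients all have one sign has exponential moments no larger than in the independent case.

Split $\xi$ by sign, and apply Cauchy–Schwarz and Hoeffding's lemma. This gives $\mathbb E[e^{\lambda\xi\cdot\mathbf x}\mid g(\mathbf x)]\le e^{\lambda^2|\xi|^2}$. Hence
$$\Pr_{\mathbf x\in B_k}\big[\xi\cdot\mathbf x>3|\xi|\sqrt K\big]\le e^{-9K/4}\le e^{-K}/2.$$

Put $\theta_k=t_k-10K/t_k$, which is at least $t_k/2$ for large $k$. Note that $3|\xi|\sqrt K\le|\xi|^2t_k/4+9K/t_k$. So with probability at least $e^{-K}/2$,
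$$w\cdot g(\mathbf x)\ge\theta_k-|\xi|^2t_k/4\ge\theta_k(1-|\xi|^2/2).$$
The right side is positive and at least $\theta_k|w|$. In particular $w\ne0$.

**The limit.** Pass to a subsequence along which $w/|w|$ converges to a unit vector $v$. The closed halfspace $H=\{z:v\cdot z\ge t-10K/t\}$ then has $\gamma(A\cap H)\ge e^{-K}\alpha/2$. The Gaussian tail bound gives $\gamma(H)\le e^{10K}\alpha$. Therefore $J(A,H)\ge e^{-11K}/4$, which is at least a constant power of $\delta$. ∎

## References

[Aus20] T. Austin. Multi-variate correlation and mixtures of product measures. *Kybernetika*, 2020.

[BD15] V. Bentkus and D. Dzindzalieta. A tight Gaussian bound for weighted sums of Rademacher random variables. *Bernoulli*, 2015.

[Bec75] W. Beckner. Inequalities in Fourier analysis. *Ann. of Math.*, 1975.

[BKS99] I. Benjamini, G. Kalai and O. Schramm. Noise sensitivity of Boolean functions and applications to percolation. *Publ. Math. IHÉS*, 1999.

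[Bon70] A. Bonami. Étude des coefficients de Fourier des fonctions de $L^p(G)$. *Ann. Inst. Fourier*, 1970.

[Bor85] C. Borell. Geometric bounds on the Ornstein–Uhlenbeck velocity process. *Z. Wahrsch. Verw. Gebiete*, 1985.

[Che25] Y. Chen. Talagrand's convolution conjecture up to loglog via perturbed reverse heat. arXiv:2511.19374.

[EL18] R. Eldan and J. R. Lee. Regularization under diffusion and anticoncentration of the information content. *Duke Math. J.*, 2018.

[Eld15] R. Eldan. A two-sided estimate for the Gaussian noise stability deficit. *Invent. Math.*, 2015.

[Ell11] D. Ellis. Almost isoperimetric subsets of the discrete cube. *Combin. Probab. Comput.*, 2011.

[ELS20] R. Eldan, J. Lehec and Y. Shenfeld. Stability of the logarithmic Sobolev inequality via the Föllmer process. *Ann. Inst. H. Poincaré Probab. Statist.*, 2020.

[Gro75] L. Gross. Logarithmic Sobolev inequalities. *Amer. J. Math.*, 1975.

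[JP83] K. Joag-Dev and F. Proschan. Negative association of random variables with applications. *Ann. Statist.*, 1983.

[KeLi18] N. Keller and N. Lifshitz. Approximation of biased Boolean functions of small total influence by DNF's. *Bull. Lond. Math. Soc.*, 2018.

[KK19] N. Keller and O. Klein. Biased halfspaces, noise sensitivity, and local Chernoff inequalities. *Discrete Analysis*, 2019.

[KKL88] J. Kahn, G. Kalai and N. Linial. The influence of variables on Boolean functions. *FOCS*, 1988.

[KKM16] G. Kalai, N. Keller and E. Mossel. On the correlation of increasing families. *J. Combin. Theory Ser. A*, 2016.

[KKMO07] S. Khot, G. Kindler, E. Mossel and R. O'Donnell. Optimal inapproximability results for MAX-CUT and other 2-variable CSPs? *SIAM J. Comput.*, 2007.

[KL18] P. Keevash and E. Long. A stability result for the cube edge isoperimetric inequality. *J. Combin. Theory Ser. A*, 2018.

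[KS21] N. Kirshner and A. Samorodnitsky. A moment ratio bound for polynomials and some extremal properties of Krawchouk polynomials and Hamming spheres. *IEEE Trans. Inform. Theory*, 2021.

[Leh16] J. Lehec. Regularization in $L_1$ for the Ornstein–Uhlenbeck semigroup. *Ann. Fac. Sci. Toulouse Math.*, 2016.

[LGF26] J. Lu, S. Guo and E. X. Fang. Weak-type bounds for convolution on the Boolean hypercube. arXiv:2608.15515.

[MN15] E. Mossel and J. Neeman. Robust optimality of Gaussian noise stability. *J. Eur. Math. Soc.*, 2015.

[MN18] E. Mossel and J. Neeman. Noise stability and correlation with half spaces. *Electron. J. Probab.*, 2018.

[O'D14] R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.

[PS19] Y. Polyanskiy and A. Samorodnitsky. Improved log-Sobolev inequalities, hypercontractivity and uncertainty principle on the hypercube. *J. Funct. Anal.*, 2019.

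[Sym26] Symmetry breaking and phase transitions in Gaussian noise stability. Preprint, arXiv:2612.31389.
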